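\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}

\DeclareMathOperator*{\colim}{colim}
\newcommand{\Cat}{\mathrm{Cat}^{\mathrm{perf}}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spf}{\mathrm{Sp}^{\mathrm{fin}}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Lace}{\mathrm{Lace}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Kinv}{\mathrm{K}^{\mathrm{inv}}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\cofib}{\mathrm{cofib}}
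\newcommand{\Res}{\mathrm{Res}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Himp}{H^{\mathrm{imp}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}

\title[The uniqueness of THH]{K\"unneth invariants of stable categories:\\ The uniqueness of topological Hochschild homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study localizing invariants of stable categories which preserve filtered colimits and satisfy the K\"unneth formula. We prove that topological Hochschild homology is the only such invariant with values in spectra. Over any commutative base ring, and with coefficients in any field, we prove that such an invariant is either $\A^1$-invariant or Hochschild homology. Both results come from a non-vanishing theorem for the Goodwillie derivative in the bimodule direction.
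\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Trace methods rest on the theorem of Dundas and McCarthy \cite{DM} that topological Hochschild homology is the first derivative of algebraic K-theory. Harpaz, Nikolaus and Saunier \cite{HNS} proved this for all stable categories by comparing two universal properties. As they point out, the two are of different natures. K-theory is universal among functors of a stable category \cite{BGT13}, whereas their characterization of $\THH$ requires a bimodule as a second variable. One would like to know what singles out $\THH$ as an invariant of stable categories alone.

The purpose of this article is to show that the K\"unneth formula does so. Let $k$ be an $\E_\infty$-ring, let $\Cat_k$ be the category of small idempotent-complete $k$-linear stable categories, and let $\Dcal$ be a stable presentably symmetric monoidal category.

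\begin{defi}
A \emph{K\"unneth invariant} is a symmetric monoidal functor $F\colon\Cat_k\to\Dcal$ which preserves filtered colimits and sends localization sequences to exact sequences. It is \emph{$\A^1$-invariant} if $F(k)\to F(k[x])$ is an equivalence.
\end{defi}

\begin{thm}\label{thm:sphere}
Every K\"unneth invariant $\Cat\to\Sp$ is equivalent to $\THH$ as a symmetric monoidal functor.
\end{thm}

No circle action, trace property, connectivity estimate or comparison map is assumed. In Tannakian terms, the category of localizing motives has exactly one fibre functor over the sphere spectrum. Its automorphisms are known: by a theorem of Ramzi \cite{Ram25} they form a disjoint union of circles indexed by $\widehat{\Z}$.

With field coefficients, K\"unneth invariants are noncommutative counterparts of Weil cohomology theories. Hochschild homology is the standard example \cite{CT}. We show that any other example must be homotopy invariant.

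\begin{thm}\label{thm:field}
Let $k$ be a commutative ring, $\kappa$ a field and $F\colon\Cat_k\to\Mod_\kappa$ a K\"unneth invariant. Then either $F$ is $\A^1$-invariant, or there are a ring homomorphism $k\to\kappa$ and a symmetric monoidal equivalence
\[ F(\Ccal)\simeq\HH(\kappa\otimes_k\Ccal/\kappa). \]
\end{thm}

We do not know whether the first case occurs. For instance, we do not decide whether Blanc's topological K-theory \cite{Blanc} satisfies the K\"unneth formula on all dg categories. We can exclude the first case at chromatic heights at least two, which gives the following.

\begin{thm}\label{thm:height}
Let $E$ be a Lubin--Tate theory of height $n\geq2$ at an odd prime, and let $F$ be a K\"unneth invariant on $\Cat$ with values in $K(n)$-local $E$-modules. Then there is a map $E\to E'$ of Lubin--Tate theories such that $L_{K(n)}(E'\otimes_EF)\simeq L_{K(n)}(E'\otimes\THH)$.
\end{thm}

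In particular, if $k$ is $K(n)$-acyclic then $\Cat_k$ carries no such invariant at all (Corollary~\ref{cor:relative}), even though $\K(k)$ may have height $n$ by redshift.

\medskip

Let us describe the method. Following \cite{HNS}, any localizing invariant $F$ can be differentiated in the bimodule direction. For a K\"unneth invariant the derivative at the sphere is a commutative algebra $\partial F$, and
\[ \partial F\otimes F\simeq\partial F\otimes\THH . \]
This much is a consequence of the Dundas--McCarthy theorem and Efimov's rigidity theorem \cite{Efimov}, and is essentially contained in the computation of the endomorphisms of $\THH$ by Ramzi \cite{Ram25}, found independently by Efimov. The formula is empty when $\partial F=0$. For general localizing invariants that case is common: the Taylor tower need not converge, and a vanishing derivative does not force $\A^1$-invariance. Our main technical result, Theorem~\ref{thm:key}, says that in the presence of a K\"unneth formula over a field it does.

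The proof has two halves. In Section~\ref{sec:Gm} we use that the homology of the multiplicative group is a Hopf algebra. If the theory is not $\A^1$-invariant, we find classes on the affine line which do not come from any covering $x\mapsto x^n$ and which survive on a finite thickening $\bS[x]/x^m$ of the origin. By the K\"unneth formula they are still detected by the nilpotent function $t_1\cdots t_r$ on the $r$-th power of that thickening. In Section~\ref{sec:nilp} we show that, after blowing up the origin, this function factors through a sheaf of connectivity $r/m$. It thus defines a laced object for a highly connective bimodule, which is where trace methods apply, and for large $r$ this shows that the derivative is not zero. In Section~\ref{sec:class} we construct an augmentation of $\partial F$, and use Mitchell's theorem to rule out $\A^1$-invariance over the sphere.

Several ingredients have classical sources. The nilpotence of transfers in Lemma~\ref{lmm:transfer} is Farrell's \cite{Farrell}. The Hopf-theoretic arguments are variants of those for Hopf modules and integrals \cite{Sweedler}. The use of the blow-up is in the spirit of Lipman and Teissier's treatment of the Brian\c{c}on--Skoda theorem \cite{LiTe}. The passage from $\F_p$ to the sphere uses Mandell's theorem \cite{Mandell} in the manner of \cite{Yuan,Ram25}.

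\subsection{Conventions}
Categories are $\infty$-categories and $\K$ is nonconnective K-theory. We write $U\colon\Cat\to\Mot$ for the universal finitary localizing invariant, $\one$ for the unit motive, and $U(A)=U(\Perf(A))$. Thus $\K(Z)=\map(\one,Z)$, and K\"unneth invariants are the same as colimit-preserving symmetric monoidal functors out of $\Mot$, or out of its $k$-linear version $\Mot_k$ \cite{BGT13,BGT14}. The rings $\bS[x]$, $\bS[x^{\pm1}]$ and $R_m=\bS[x]/x^m$ are spherical algebras of (pointed) commutative monoids. Spectral schemes are quasi-compact and separated, with connective structure sheaf.

\section{The derivative of a K\"unneth invariant}

\subsection{Nilpotent laced objects}
Let $\Ccal\in\Cat$ and let $M$ be a bimodule, viewed as a colimit-preserving endofunctor of $\mathrm{Ind}(\Ccal)$. Recall from \cite{HNS} the stable category $\Lace(\Ccal,M)$ of pairs $(P,g)$ with $P\in\Ccal$ and $g\colon P\to MP$. Let $\Nil(\Ccal,M)$ be the thick subcategory generated by the objects $(P,0)$, and put
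\[ \Lcal(\Ccal,M)=\cofib\big(U(\Ccal)\to U(\Nil(\Ccal,M))\big). \]
This is a reduced functor of $M$, so it comes with a stabilization map
\[ \sigma\colon\Lcal(\Ccal,M)\to\Omega\Lcal(\Ccal,\Sigma M). \]
For a quasi-coherent sheaf $\Mcal$ on a spectral scheme $Y$ we write $\Nil(Y,\Mcal)$ and $\Lcal(Y,\Mcal)$ for the values on $(\Perf(Y),\Mcal\otimes-)$. For a spectrum $V$ we abbreviate $\Lcal(V)=\Lcal(\Spf,V\otimes-)$. Finally, $\Nil=\Nil(\Spf,\id)$ is the category of $x$-torsion perfect $\bS[x]$-modules.

\begin{lmm}\label{lmm:nil}
\leavevmode
\begin{enumerate}
\item $\Nil(\Perf(B),M)\simeq\Perf(B\oplus\Sigma^{-1}M)$, naturally in the ring spectrum $B$ and the bimodule $M$.
\item $\Nil(\Ccal,M)\otimes\Ccal'\simeq\Nil(\Ccal\otimes\Ccal',M\boxtimes\id)$, and $\Lcal(Y,\Mcal)$ satisfies Zariski descent in $Y$.
\item $(P,g)$ lies in $\Nil(\Ccal,M)$ if and only if some iterate $P\to M^jP$ of $g$ is null. This holds for every laced object of $(Y,\Mcal)$ when $\Mcal$ is $1$-connective.
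\end{enumerate}
\end{lmm}
\begin{proof}
We have $\map((P,0),(P',g))\simeq\map(P,\fib(g))$. In particular the endomorphism ring of the generator $(B,0)$ is the split square-zero extension in (1), see \cite[\S\S2.1--2.2]{HNS}. The same formula shows that the comparison functor in (2) is fully faithful on generators. Likewise the base change of the $\Perf(Y)$-linear category $\Nil(Y,\Mcal)$ to a quasi-compact open $Y'$ is $\Nil(Y',\Mcal|_{Y'})$, which gives descent by Thomason--Trobaugh localization.

The objects with a null iterate are those with $\colim_jM^jP=0$, so they form a thick subcategory. An ind-object of it which is right orthogonal to all $(P,0)$ has an invertible structure map, hence is zero. So the $(P,0)$ generate it. The last claim holds because $Y$ has finite cohomological dimension.
\end{proof}

We shall use trace methods in the following form. Let $\Mot_{\geq0}$ be the closure under colimits of the motives of connective ring spectra; it is stable under tensor products. For a motive $Z$ let $\Kinv(Z)$ be the fibre of the trace $\K(Z)\to\TC(Z)$.

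\begin{thm}[\cite{DGM,Goodwillie,CMM}]\label{thm:dgm}
Let $A\to A'$ be a map of connective ring spectra which is surjective on $\pi_0$ with nilpotent kernel. Then $\Kinv(A)\simeq\Kinv(A')$, and the trace identifies the rationalized relative K-theory with the relative term of $(\Q\otimes\THH)^{hS^1}$. Moreover $\TC/p$ preserves colimits of connective cyclotomic spectra, so $\Kinv/p$ preserves colimits in $\Mot_{\geq0}$.
\end{thm}

\subsection{The motive of THH}
Efimov proved that $\Mot_k$ is rigid \cite[Theorem 0.3]{Efimov}. We need three standard consequences, see \cite[Chapter 1, \S9]{GR} and \cite{Efimov,Ram26}.
\begin{itemize}
\item[(a)] The functor $Z\mapsto\K(Z\otimes-)$ is an equivalence from $\Mot$ to the category of colimit-preserving functors $\Mot\to\Sp$.
\item[(b)] The right adjoint $r$ of $\THH\colon\Mot\to\Sp$ preserves colimits and satisfies the projection formula.
\item[(c)] A monoidal transformation $F\to F'$ of K\"unneth invariants is an equivalence.
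\end{itemize}
For (c), note that $\Mot_k$ is generated by sequential colimits along trace-class maps, and that a trace-class map $Z\to Z'$ provides a diagonal filler $F'(Z)\to F(Z')$ in its naturality square.

Put $\Theta=r(\bS)$. It is a commutative algebra in $\Mot$, with a circle action inherited from $\THH$.

\begin{prop}\label{prop:theta}
\leavevmode
\begin{enumerate}
\item $\Theta\otimes Z\simeq\Theta\otimes\THH(Z)$ as symmetric monoidal functors $\Mot\to\Mod_\Theta(\Mot)$, and $\K(\Theta\otimes Z)\simeq\THH(Z)$.
\item $\THH(\Theta)\simeq\bS^{S^1}$ as commutative algebras with circle action.
\item $\Theta\simeq\colim_d\Omega^d\Lcal(\Sigma^d\bS)$.
\end{enumerate}
\end{prop}
\begin{proof}
By (b), both sides of the first equivalence are $r(\THH(Z))$, and (1) follows. Part (2) is Ramzi's computation of the Day convolution of $\THH$ with itself \cite[\S2]{Ram25}.

By \cite[Theorem 4.42]{HNS}, $\THH(\Ccal)$ is the colimit of the spectra $\Omega^d\widetilde{\K}(\Lace(\Ccal,\Sigma^d))$. Neither negative K-groups nor idempotent completion affect this colimit. The transition maps are induced by squares with vertices $\Lace(\Ccal,M)$, $\Ccal$, $\Ccal$ and $\Lace(\Ccal,\Sigma M)$, whose last vertex may be replaced by the full subcategory $\Nil(\Ccal,\Sigma M)$. So the colimit is unchanged if we replace $\Lace$ by $\Nil$ throughout. Now (3) follows from Lemma~\ref{lmm:nil}(2) and (a).
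\end{proof}

By (3), the algebra $\partial F:=F(\Theta)$ is the derivative of a K\"unneth invariant $F\colon\Mot\to\Dcal$ at $(\Spf,\id)$. Applying $F$ to (1) and (2), and extending scalars, we obtain:

\begin{cor}\label{cor:torsor}
There is an equivalence of $\partial F$-algebras $\partial F\otimes\partial F\simeq(\partial F)^{S^1}$, equivariant for the action on the second factor. Any map of commutative algebras $\partial F\to R$ induces a symmetric monoidal equivalence $R\otimes F\simeq R\otimes\THH$.
\end{cor}

\subsection{K\"unneth homology theories}
The non-vanishing theorem takes place at the level of homotopy groups.

\begin{defi}
A \emph{K\"unneth homology theory} over a field $\kappa$ is a symmetric monoidal homological functor $h$ from the homotopy category of $\Mot$ to super vector spaces over $\kappa$, which preserves direct sums and takes $\Sigma\one$ to an odd line.
\end{defi}

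An example is $\bigoplus_i\pi_iF$ for a K\"unneth invariant $F\colon\Cat\to\Mod_\kappa$. Any such $h$ preserves sequential colimits, and kills the Hopf map $\eta$ for parity reasons. A class $c\in\K_i(Z)$ has an image $h(c)\in h(Z)$. We write $h(A)$ for $h(U(A))$.

Let $N$ be the fibre of $\ev_0\colon U(\bS[x])\to\one$. We say that $h$ is $\A^1$-invariant if $h(N)=0$. The next two sections prove the following.

\begin{thm}\label{thm:key}
A K\"unneth homology theory $h$ with $h(\Theta)=0$ is $\A^1$-invariant.
\end{thm}

The hypothesis will enter through a uniform vanishing statement.

\begin{lmm}\label{lmm:uniform}
If $h(\Theta)=0$, there is an integer $d\geq1$ such that $h$ kills the map $\sigma^d\colon\Lcal(\Ccal,M)\to\Omega^d\Lcal(\Ccal,\Sigma^dM)$ for all $(\Ccal,M)$.
\end{lmm}
\begin{proof}
For a spectrum $V$ let $\Lcal'(V)$ be the cofibre of $\one\to U(\Lace(\Spf,V\otimes-))$. It agrees with $\Lcal(V)$ when $V$ is $1$-connective. The laced object $(\bS,\id)$ gives a class $\tau_0\in\K_0(\Lcal'(\bS))$, with stabilizations $\tau_d\in\K_d(\Lcal'(\Sigma^d\bS))$. By Proposition~\ref{prop:theta}(3), $h(\tau_d)=0$ for some $d\geq1$.

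The tensor product of laced objects \cite[\S2.3]{HNS} gives a map
\[ \Lcal'(V)\otimes U(\Nil(\Ccal,M))\longrightarrow\Lcal(\Ccal,V\otimes M). \]
It is a natural transformation of reduced functors of $V$, so it commutes with stabilization. Multiplication by $\tau_0$ is the split surjection $U(\Nil(\Ccal,M))\to\Lcal(\Ccal,M)$. Its composite with $\sigma^d$ is therefore multiplication by $\tau_d$, which $h$ kills.
\end{proof}

\section{The multiplicative group}\label{sec:Gm}

Throughout this section $h$ is an arbitrary K\"unneth homology theory over $\kappa$.

\subsection{The Hopf algebra of the circle}
Sending a space $T$ to $U((\Sp^T)^\omega)$ is a symmetric monoidal functor from spaces to motives, equipped with an assembly map from $\bS[T]\otimes\one$. Its value on the circle group $\T=B\Z$ is
\[ G=U(\bS[x^{\pm1}]). \]
Hence $H=h(G)$ is a commutative Hopf superalgebra, whose comultiplication $\Delta$ is induced by $x\mapsto x\otimes x$. The $n$-th power map of $\T$ induces the endomorphism $\psi_n\colon x\mapsto x^n$.

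Let $\delta\in H$ be the image under assembly of the fundamental class of $\T$, that is, the class of the unit $x$ in $\K_1$. It is odd and primitive, $\delta^2=0$, and $\psi_n(\delta)=n\delta$. Thus $\overline H=H/\delta H$ is again a Hopf superalgebra, on which the $\psi_n$ act.

Let $\partial_0,\partial_\infty\colon G\to\Sigma U(\Nil)$ be the boundary maps for the localizations of $\bS[x]$ and $\bS[x^{-1}]$. Let $\bar\partial_0,\bar\partial_\infty$ be their composites with the projection to $\Sigma\Lcal(\bS)$, and let $\Res\colon G\to\Sigma\one$ be the composite of $\partial_0$ with the forgetful map. The class $\partial_0\delta$ is, up to sign, that of $(\bS,0)$, so $\Res(\delta)=\pm1$. We recall the fundamental theorem, see \cite{HKVWW,Saunier,LandTamme}.

\begin{lmm}\label{lmm:bhs}
Assembly and the inclusions of $\bS[x]$ and $\bS[x^{-1}]$ induce an equivalence $(\bS[\T]\otimes\one)\oplus N\oplus N\simeq G$. The first summand is the fibre of $(\bar\partial_0,\bar\partial_\infty)$.
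\end{lmm}
\begin{proof}
The category $\Perf(\mathbb P^1_\bS)$ is generated by the exceptional pair $\Ocal(-1),\Ocal$, and the skyscrapers at $0$ and $\infty$ both have class $[\Ocal]-[\Ocal(-1)]$. Removing one of these points shows that the corresponding $\bar\partial$ restricts to an equivalence $N\simeq\Sigma\Lcal(\bS)$ on the opposite chart; it vanishes on its own chart. Removing both shows that the fibre of $(\bar\partial_0,\bar\partial_\infty)$ is $\one\oplus\Sigma\one$, with basis the unit and the class of $x$.
\end{proof}

We regard $h(N)$ as a subspace of $H$ through $\bS[x]$. It is a subcoalgebra, because $(\ev_0\otimes1)\Delta$ and $(1\otimes\ev_0)\Delta$ factor through $\ev_0$.

\begin{lmm}\label{lmm:hopf}
The annihilator of $\delta$ in $H$ is $\delta H$, and the pairing $(y,z)\mapsto\Res(yz)$ on $H$ is nondegenerate.
\end{lmm}
\begin{proof}
Let $I$ be a nonzero ideal in a Hopf superalgebra $H'$ with $\Delta I\subseteq I\otimes H'$. We claim that $1\in I$. The identity $y=\sum\varepsilon(y')y''$ shows that the counit $\varepsilon$ is nonzero on $I$. If $y\in I$ and $\varepsilon(y)=1$, then $1=\sum y'S(y'')\in I$, where $S$ is the antipode.

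Take first $I=\mathrm{Ann}(\delta)/\delta H\subseteq\overline H$. If $\delta y=0$ then $(\delta\otimes1+1\otimes\delta)\Delta y=0$, so the image of $\Delta y$ in $H\otimes\overline H$ is killed by $\delta\otimes1$. Thus $\Delta I\subseteq I\otimes\overline H$. As $\delta\neq0$, we get $I=0$.

Next let $I\subseteq H$ be the radical of the pairing. Then $I\otimes H$ is the radical of the $H$-valued pairing $(w,w')\mapsto(\Res\otimes1)(ww')$ on $H\otimes H$. The substitution $x_1\mapsto x_1x_2$ is an automorphism of $\bS[x_1,x_2^{\pm1}]$ over $\bS[x_2^{\pm1}]$ which preserves the locus $x_1=0$. So the induced ring automorphism $\theta$ of $H\otimes H$ satisfies $(\Res\otimes1)\theta=\Res\otimes1$, and preserves the radical. Hence $\Delta I=\theta(I\otimes1)\subseteq I\otimes H$. As $\Res(\delta)\neq0$, we get $I=0$.
\end{proof}

\subsection{Thickenings of the origin and transfers}
Let $\Dcal_m$ be the thick subcategory of $R_m$-modules generated by $\bS$.

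\begin{lmm}\label{lmm:stages}
Restriction of scalars induces an equivalence $\colim_m\Dcal_m\simeq\Nil$.
\end{lmm}
\begin{proof}
It suffices to compare the endomorphism spectra of $\bS$, which are dual to $\bS\otimes_{R_m}\bS$ and $\bS\otimes_{\bS[x]}\bS$. Give $x$ weight one. The fibre of $\bS\otimes_{\bS[x]}R_m\to\bS$ is a graded $R_m$-module concentrated in weight $m$. The transition map between consecutive fibres is null as a map of graded $R_{m+1}$-modules, since its source lies in weight $m+1$ and its target in weight $m$. After applying $-\otimes_{R_m}\bS$, we see that the fibres of $\bS\otimes_{\bS[x]}\bS\to\bS\otimes_{R_m}\bS$ form a tower with null transition maps. Now dualize.
\end{proof}

\begin{lmm}\label{lmm:separated}
The map $h(N)\to\lim_mh(R_m)$ is injective.
\end{lmm}
\begin{proof}
Let $y$ be in the kernel and $z\in H$. The localization sequence is $\Perf(\bS[x])$-linear, so $\partial_0(yz)=\pm y\cdot\partial_0z$. The class $\partial_0z$ comes from some $\Dcal_m$, on which $\Perf(\bS[x])$ acts through $\Perf(R_m)$. So $\Res(yz)=0$, and $y=0$ by Lemma~\ref{lmm:hopf}.
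\end{proof}

Let $t_n\colon G\to G$ be the transfer, given by restriction of scalars along $\psi_n$.

\begin{lmm}\label{lmm:transfer}
We have $t_n(\delta\,\psi_n(z))=\delta z$ for $z\in H$. For each $y\in H$, the class $t_n(y)$ lies in $\kappa\oplus\kappa\delta$ for all large $n$.
\end{lmm}
\begin{proof}
The transfer of $x\in\K_1(\bS[x^{\pm1}])=\K_1(\Z[x^{\pm1}])$ is the determinant $\pm x$ of a companion matrix. The class of $-1$ is $\eta$, so $t_n(\delta)=\delta$. The first claim follows by the projection formula.

The transfer commutes with $\partial_0$ and $\partial_\infty$, acting on $\Nil$ by $(P,g)\mapsto(P,g^n)$. If $n\geq m$, the restriction of this functor to $\Dcal_m$ factors through $\Spf\to\Nil$, because $x\mapsto x^n$ defines a map $\bS[x]\to R_m$ factoring through $\bS$. By Lemma~\ref{lmm:stages}, $\bar\partial_0t_n(y)=\bar\partial_\infty t_n(y)=0$ for large $n$. We conclude by Lemma~\ref{lmm:bhs}.
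\end{proof}

\subsection{Imprimitive classes}
We call the elements of
\[ \Himp=\delta H+\sum_{n\geq2}\psi_n(H) \]
\emph{imprimitive}. For Hochschild homology, $\overline H=\kappa[x^{\pm1}]$ and $H/\Himp$ has basis $x,x^{-1}$.

\begin{prop}\label{prop:primitive}
If $h(N)\subseteq\Himp$, then $h(N)=0$.
\end{prop}
\begin{proof}
The antipode preserves $\Himp$ and exchanges the two copies of $h(N)$. So $H=\Himp$ by Lemma~\ref{lmm:bhs}. Iterating, we find that for every $n_0$,
\[ \overline H=\sum_{n\geq n_0}\psi_n(\overline H). \]
Suppose $h(N)\neq0$, and let $C\subseteq\overline H$ be its image. The counit is nonzero on $h(N)$ and zero on $\delta H$, so $C$ is a nonzero subcoalgebra. It does not contain $1$. Indeed, otherwise $\delta=\delta y$ with $y\in h(N)$, whereas $\Res(\delta y)=\pm\ev_0(y)=0$.

Choose a simple subcoalgebra $C_0\subseteq C$. A simple subcoalgebra of a sum of subcoalgebras lies in one of them \cite[\S8.0]{Sweedler}. So $C_0\subseteq\psi_n(\overline H)$ for arbitrarily large $n$. Let $y\in H$ represent a nonzero element of $C_0$, and choose such an $n$ with $t_n(\delta y)\in\kappa\oplus\kappa\delta$. Write $y\equiv\psi_n(z)$ modulo $\delta H$. Then
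\[ \delta z=t_n(\delta y)=a+b\delta,\qquad a,b\in\kappa. \]
Multiplying by $\delta$ gives $a=0$, so $z\equiv b$ modulo $\delta H$ by Lemma~\ref{lmm:hopf}. Then $y\equiv b$, so that $1\in C$. This is a contradiction.
\end{proof}

To recognize imprimitive classes we use a quotient of $G$ on whose $\THH$ the circle acts freely.

\begin{cons}
If $\kappa$ has characteristic zero, put $\Lambda=\Q$ and
\[ \Pi=\Lambda\otimes\cofib(\bS[\T]\otimes\one\to G). \]
If $\kappa$ has characteristic $p$, the $p$-fold covering of $\T$ induces a map $V\colon G_{hC_p}\to G$, where $C_p\subseteq\T$ acts by translation. We then put $\Lambda=\bS/p$ and $\Pi=\Lambda\otimes\cofib(V)$.

Let $q\colon G\to\Pi$ be the canonical map. Call an integer \emph{admissible} if it is invertible in $\kappa$. For admissible $n\geq1$, the $n$-th power map of $\T$ induces an endomorphism $\psi_n$ of $\Pi$ compatible with $q$.
\end{cons}

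Recall that $\THH((\Sp^T)^\omega)\simeq\bS[LT]$, naturally in the space $T$ \cite{NS,CCRY}. Write $L_n\T\subseteq L\T$ for the loops of degree $n$.

\begin{lmm}\label{lmm:Pi}
\leavevmode
\begin{enumerate}
\item As a spectrum with circle action, $\THH(\Pi)$ is the sum of the $\Lambda\otimes\bS[L_n\T]$ over all admissible $n$. Each summand is equivalent to $\Lambda\otimes\bS[S^1]$, and $\psi_n$ maps the summand of index $1$ by an equivalence onto that of index $n$.
\item There is a linear map $\lambda\colon h(\Pi)\to H/\Himp$ such that $\lambda q$ is the projection and $\lambda\psi_n=0$ for all admissible $n\geq2$.
\end{enumerate}
\end{lmm}
\begin{proof}
(1) On $\THH$, assembly is the inclusion of $L_0\T$. The group $C_p$ acts freely on $L_n\T$ with quotient $L_{pn}\T$, so $V$ is the inclusion of the components of degree divisible by $p$. For $n\neq0$ we have $L_n\T\simeq S^1/C_{|n|}$. The map $L_1\T\to L_n\T$ is a covering of degree $|n|$, hence a $\Lambda$-equivalence if $n$ is admissible.

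(2) In characteristic zero $h(\Pi)=H/(\kappa\oplus\kappa\delta)$ and there is nothing to prove. In characteristic $p$, consider the homotopy orbit spectral sequence for $h(G_{h\T})$. Its first differential is multiplication by $\delta$, so $h(G_{h\T})=\overline H$ by Lemma~\ref{lmm:hopf}. The endomorphism $\psi_p$ of $\overline H$ is injective: if $\delta\psi_p(z)=0$, then $\delta z=0$ by Lemma~\ref{lmm:transfer}. The map $V$ lies over the endomorphism $\psi_p$ of $G_{h\T}$, so on cofibres we get a map
\[ h(\cofib V)\longrightarrow\overline H/\psi_p(\overline H) \]
commuting with the admissible $\psi_n$. Finally $h(\Pi)=h(\bS/p\otimes\one)\otimes h(\cofib V)$, and we retract the first factor onto its bottom class.
\end{proof}

\section{Nilpotent functions and connective bimodules}\label{sec:nilp}

\subsection{Laced K-theory of connective sheaves}
We keep the notation of the previous section. Let $Y$ be a spectral scheme and $\Mcal$ a quasi-coherent sheaf on $Y$.

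\begin{lmm}\label{lmm:trace}
If $\Mcal$ is $1$-connective, the trace is an equivalence
\[ \K(\Lcal(Y,\Mcal)\otimes\Pi)\xrightarrow{\ \simeq\ }\THH(\Lcal(Y,\Mcal)\otimes\Pi)^{hS^1}. \]
\end{lmm}
\begin{proof}
By Lemma~\ref{lmm:nil} we may assume that $Y$ is affine. Then $\Lcal=\Lcal(Y,\Mcal)$ is the relative motive of a split square-zero extension of connective rings. In characteristic zero, $\Pi$ is a retract of $\Q\otimes G$ and Theorem~\ref{thm:dgm} applies directly.

In characteristic $p$, the functor $Z\mapsto\Kinv(\Lcal\otimes Z)/p$ on $\Mot_{\geq0}$ preserves colimits and vanishes on generators, by the same theorem. It therefore vanishes on $\cofib(V)$, that is, $\K(\Lcal\otimes\Pi)\simeq\TC(\Lcal\otimes\Pi)$. The cyclotomic spectrum $\THH(\Lcal\otimes\Pi)$ is connective, and its circle action is induced by Lemma~\ref{lmm:Pi}. So its Tate constructions for finite subgroups vanish, and its $\TC$ is the spectrum of homotopy fixed points \cite{NS}.
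\end{proof}

The functor $(P,g)\mapsto(P[x^{\pm1}],xg)$ induces a map
\[ \rho\colon\Lcal(Y,\Mcal)\longrightarrow\Lcal(Y,\Mcal)\otimes G. \]

\begin{prop}\label{prop:connective}
Suppose that $h(\Theta)=0$, and let $d$ be as in Lemma~\ref{lmm:uniform}. If $\Mcal$ is $(d+1)$-connective, then for every $c\in\K_0(\Lcal(Y,\Mcal))$ we have
\[ h(\rho c)\in h(\Lcal(Y,\Mcal))\otimes\Himp. \]
\end{prop}
\begin{proof}
Write $\Lcal=\Lcal(Y,\Mcal)$. Choose a generator of $\Perf(Y)$, with endomorphism ring $B$. By Lemma~\ref{lmm:nil}, $\Nil(Y,\Mcal)=\Perf(B\oplus I)$ for a bimodule $I$ which is an exact functor of $\Mcal$. Giving $I$ weight one yields an equivariant decomposition $\THH(\Lcal)=\bigoplus_{w\geq1}T_w$, natural in $\Mcal$. By inspection of the cyclic bar construction, $T_1\simeq\bS[S^1]\otimes\THH(B,I)$ is exact in $\Mcal$.

On spectra with induced circle action, homotopy fixed points commute with direct sums and inject on homotopy groups. By Lemmas~\ref{lmm:Pi} and~\ref{lmm:trace} we therefore have
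\[ \K(\Lcal\otimes\Pi)\simeq\bigoplus_{w\geq1,\ n\text{ admissible}}K_{w,n},\qquad K_{w,n}=(T_w\otimes\Lambda\otimes\bS[L_n\T])^{hS^1}, \]
and classes in this spectrum are detected in $\THH(\Lcal\otimes\Pi)$.

The map $\rho$ is induced by the ring map $B\oplus I\to(B\oplus I)[x^{\pm1}]$ which multiplies $I$ by $x$. It turns the weight into both the weight and the degree in $x$. Hence it sends $T_w$ to $T_w\otimes\bS[L_w\T]$, and
\[ (1\otimes q)\rho c=\sum_{n\geq1\text{ admissible}}c_n,\qquad c_n\in\pi_0K_{n,n}, \]
is a finite sum.

For $n\geq2$, the class $c_n$ is in the image of $1\otimes\psi_n$ by Lemma~\ref{lmm:Pi}(1). So $(1\otimes\lambda)h(c_n)=0$. For $n=1$, consider
\[ \sigma^d\colon\Sigma^d\Lcal(Y,\Sigma^{-d}\Mcal)\longrightarrow\Lcal(Y,\Mcal). \]
It is an equivalence on the weight one part of $\THH$, as that part is exact. Since $\Sigma^{-d}\Mcal$ is $1$-connective, the above decomposition also applies to the source. So $c_1$ is in the image of $\sigma^d\otimes\Pi$, and $h(c_1)=0$ by Lemma~\ref{lmm:uniform}. Altogether $(1\otimes\lambda q)h(\rho c)=0$, which is the claim.
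\end{proof}

\subsection{Blowing up}
On an affine scheme, a function which factors through a $1$-connective sheaf is zero. The next lemma shows that this can fail badly on a scheme whose motive contains that of an affine one.

\begin{lmm}\label{lmm:blowup}
Let $m,j\geq1$ and $r=mj$. Let $R=R_m^{\otimes r}$, with coordinates $t_1,\dots,t_r$, and let $f=t_1\cdots t_r$. There is a spectral scheme $Y$ over $R$ such that:
\begin{enumerate}
\item $U(R)\to U(\Perf(Y))$ admits a retraction;
\item $f\colon\Ocal_Y\to\Ocal_Y$ factors through a $j$-connective quasi-coherent sheaf.
\end{enumerate}
\end{lmm}
\begin{proof}
Let $\pi\colon\widetilde Y\to\Spec\,\bS[t_1,\dots,t_r]$ be the blow-up of the origin, glued from the monoid algebras $\bS[t_i,t_1/t_i,\dots,t_r/t_i]$. It is proper, locally almost of finite presentation and of finite Tor-amplitude, and $\pi_*\Ocal\simeq\Ocal$. All of this can be checked after base change to $\Z$, where $\pi$ is the usual blow-up. So $\pi_*$ preserves perfect complexes \cite[Theorem 6.1.3.2]{SAG} and is a retraction of $\pi^*$. These properties pass to the derived base change $Y$ of $\widetilde Y$ to $R$, which proves (1).

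Let $\Ical$ be the line bundle which on the $i$-th chart is generated by $t_i$. It comes with maps $e\colon\Ical\to\Ocal$ and $s_i\colon\Ocal\to\Ical$ such that $es_i=t_i$, and $s_i$ is invertible on the $i$-th chart. The map
\[ (s_1^m,\dots,s_r^m)\colon\Ocal_Y^{\oplus r}\longrightarrow\Ical^{\otimes m} \]
is thus surjective on $\pi_0$, and its cofibre $\mathcal Q$ is $1$-connective. Its composite with $e^m$ is $(t_1^m,\dots,t_r^m)$, which is null on $Y$. Hence $e^m$ factors through $\mathcal Q$. It follows that
\[ f=(e^m)^{\otimes j}\circ(s_1\otimes\dots\otimes s_r) \]
factors through the $j$-connective sheaf $\mathcal Q^{\otimes j}$.
\end{proof}

\subsection{The non-vanishing theorem}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Assume that $h(\Theta)=0$, and let $d$ be as in Lemma~\ref{lmm:uniform}. By Proposition~\ref{prop:primitive} it is enough to show that every $y\in h(N)$ is imprimitive.

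Choose a finite-dimensional graded subcoalgebra $C\subseteq h(N)$ containing $y$. By Lemma~\ref{lmm:separated}, $C\to h(R_m)$ is injective for some $m$. Apply Lemma~\ref{lmm:blowup} with this $m$ and $j=d+1$, and regard $f$ as a ring map $\bS[x]\to R$. On $C$, the map $h(f)$ is the iterated comultiplication $C\to C^{\otimes r}$ followed by the injection $C^{\otimes r}\to h(R_m)^{\otimes r}=h(R)$. So $h(f)$ is injective on $C$.

Let $\varphi\colon\bS[x]\to R[z^{\pm1}]$ send $x$ to $fz$, so that $h(\varphi)=(h(f)\otimes1)\Delta$. We claim that
\begin{equation}\label{eq:claim}
h(\varphi)(y)\in h(R)\otimes\Himp.
\end{equation}
Granting this, the image of $\Delta y$ in $C\otimes(H/\Himp)$ vanishes, by injectivity of $h(f)$ on $C$. Applying the counit to the first factor gives $y\in\Himp$, as required.

Base change along $\varphi$ is given by the bimodule $R[z^{\pm1}]$, on which $x$ acts by $fz$. Since $f$ is nilpotent, Lemma~\ref{lmm:nil} shows that this bimodule is an object $\Gamma$ of $\Nil\otimes\Perf(R[z^{\pm1}])$. In other words, base change along $\varphi$ is contraction with $\Gamma$ under the pairing
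\[ \Perf(\bS[x])\otimes\Nil\longrightarrow\Spf,\qquad(P,P')\mapsto P\otimes_{\bS[x]}P'. \]
Pairing with $(\bS,0)$ is $\ev_0$, which vanishes on $N$. So $h(\varphi)(y)$ is the contraction of $y$ with $h(\gamma)$, where
\[ \gamma\in\K_0(\Lcal(\bS)\otimes U(R)\otimes G) \]
is the class of $\Gamma$. For \eqref{eq:claim} it therefore suffices to show that $h(\gamma)\in h(\Lcal(\bS)\otimes U(R))\otimes\Himp$. By Lemma~\ref{lmm:blowup}(1) we may check this after pulling back to $Y$.

On $Y$, factor $f$ as $\Ocal\xrightarrow{g}\Mcal\to\Ocal$ with $\Mcal$ a $(d+1)$-connective sheaf. The laced object $(\Ocal,g)$ defines a class $c\in\K_0(\Lcal(Y,\Mcal))$ by Lemma~\ref{lmm:nil}(3). The pullback of $\gamma$ is the image of $\rho c$ under the map induced by
\[ \Lcal(Y,\Mcal)\to\Lcal(Y,\Ocal)\simeq\Lcal(\bS)\otimes U(\Perf(Y)). \]
Proposition~\ref{prop:connective} now completes the proof.
\end{proof}

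\section{The classification}\label{sec:class}

In this section $\Map$ denotes the space of maps of commutative algebras.

\subsection{Field coefficients}

\begin{lmm}\label{lmm:connected}
For every field $\kappa$, the space $\Map_\kappa(\kappa^{BS^1},\kappa)$ is connected.
\end{lmm}
\begin{proof}
In characteristic zero $\kappa^{BS^1}$ is free on a class of degree $-2$, so the space is $K(\kappa,2)$.

In characteristic $p$ we use Mandell's presentation of $\F_p^{K(\Z/p,i)}$: it is obtained from the free algebra on a class of degree $-i$ by killing the image of that class under $1-P^0$ \cite[\S6]{Mandell}. Thus $\Map_{\F_p}(\F_p^{K(\Z/p,i)},\kappa)$ is the fibre of $1-\mathrm{Frob}$ on $K(\kappa,i)$. It is connected for $i=2$ and simply connected for $i=3$. By the Eilenberg--Moore theorem for the fibrations $K(\Z/p^{j+1},2)\to K(\Z/p^j,2)\to K(\Z/p,3)$, the spaces $\Map_{\F_p}(\F_p^{K(\Z/p^j,2)},\kappa)$ form a tower of connected spaces with connected fibres. So its limit is connected. This limit is the space in question, since $\F_p^{BS^1}\simeq\colim_j\F_p^{K(\Z/p^j,2)}$.
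\end{proof}

\begin{prop}\label{prop:field}
Let $F\colon\Cat\to\Mod_\kappa$ be a K\"unneth invariant with $\partial F\neq0$. Then $\partial F\simeq\kappa^{S^1}$ as a commutative $\kappa$-algebra.
\end{prop}
\begin{proof}
Put $B=\partial F$. By Corollary~\ref{cor:torsor}, $\pi_*B\otimes_\kappa\pi_*B$ is free of rank two over the nonzero graded commutative ring $\pi_*B$. So $\pi_*B$ has dimension two. Its Poincar\'e polynomial satisfies $P^2=P\cdot(1+t^{-1})$, so it lies in degrees $0$ and $-1$. The degree one operator of the circle action is nonzero, because this is so after tensoring with $B$. Hence the unit $\kappa\to B^{hS^1}$ is an equivalence, and we obtain an algebra map
\[ \chi\colon\kappa^{BS^1}\longrightarrow B^{hS^1}\simeq\kappa. \]
By the Gysin sequence, $B\simeq\kappa\otimes_{\kappa^{BS^1}}B^{hS^1}$, where the first factor is an algebra by evaluation at the base point. By Lemma~\ref{lmm:connected}, $\chi$ is homotopic to this evaluation. So $B\simeq\kappa\otimes_{\kappa^{BS^1}}\kappa\simeq\kappa^{S^1}$.
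\end{proof}

The following lemma reduces an arbitrary base to the sphere.

\begin{lmm}\label{lmm:base}
Let $F\colon\Cat_k\to\Dcal$ be a K\"unneth invariant such that $F(k\otimes-)\simeq\THH(-)\otimes\one_\Dcal$ as symmetric monoidal functors on $\Cat$. Then there is an algebra map $\THH(k)\otimes\one_\Dcal\to\one_\Dcal$ for which $F\simeq\THH(-)\otimes_{\THH(k)}\one_\Dcal$.
\end{lmm}
\begin{proof}
The action functors $k\otimes\Ccal\to\Ccal$ give a transformation $\THH(\Ccal)\otimes\one_\Dcal\to F(\Ccal)$ of lax symmetric monoidal functors on $\Cat_k$. At the unit it is the required algebra map. So it induces a monoidal transformation $\THH(-)\otimes_{\THH(k)}\one_\Dcal\to F$. Its source is a K\"unneth invariant, since $\THH\colon\Cat_k\to\Mod_{\THH(k)}$ is one \cite{AMN}. It is therefore an equivalence by rigidity, property (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
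Suppose that $F$ is not $\A^1$-invariant, and put $F_0=F(k\otimes-)$. By Theorem~\ref{thm:key}, $\partial F_0\neq0$. By Proposition~\ref{prop:field} it admits an algebra map to $\kappa$, so $F_0\simeq\kappa\otimes\THH$ by Corollary~\ref{cor:torsor}. Now apply Lemma~\ref{lmm:base}. As $\kappa$ is discrete, the resulting map $\THH(k)\to\kappa$ factors through $\pi_0\THH(k)=k$. Finally, $\THH(\Ccal)\otimes_{\THH(k)}k\simeq\HH(\Ccal/k)$.
\end{proof}

\subsection{Excluding homotopy invariance}

\begin{lmm}\label{lmm:W}
There is a map of motives $\one\to W$ such that $h(\one)\to h(W)$ is an isomorphism for every $\A^1$-invariant K\"unneth homology theory $h$, while $\K(W)$ is $K(n)$-acyclic for all $n\geq2$ and all primes.
\end{lmm}
\begin{proof}
Let $J$ be the cofibre of the map $N\to\one$ given by evaluation at $x=1$, and let
\[ W=\colim(\one\to J\to J^{\otimes2}\to\cdots). \]
The first property is clear. The spectrum $\THH(N)$ is connective and surjects onto $\pi_0\bS$. So $\THH(J)$ is $1$-connective, and $\THH(W)=0$. Thus $\K(W)=\Kinv(W)$.

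For a connective ring spectrum $A$, the spectrum $\Kinv(A)\simeq\Kinv(\pi_0A)$ is a $\K(\Z)$-module. It is therefore $K(n)$-acyclic for $n\geq2$, by Mitchell's theorem \cite{Mitchell}. Since $W\in\Mot_{\geq0}$, Theorem~\ref{thm:dgm} shows that $\Kinv(W)/p$ is $K(n)$-acyclic, and hence so is $\Kinv(W)$.
\end{proof}

For any K\"unneth invariant $F$, the map $\bS\to\map(F(\one),F(W))$ classifying the image of $\one\to W$ factors through $\K(W)=\map(\one,W)$.

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Let $\kappa$ be the residue field of $\pi_0E$. As the prime is odd, $E/\mathfrak m$ is a homotopy commutative $E$-algebra with homotopy ring $\kappa[u^{\pm1}]$ \cite{Strickland}. So
\[ h=\pi_*(E/\mathfrak m\otimes_EF)/(u-1) \]
is a K\"unneth homology theory. The map $F(\one)\to F(W)$ is null, since $\K(W)$ is $K(n)$-acyclic and $F(W)$ is $K(n)$-local. By Lemma~\ref{lmm:W}, $h$ is not $\A^1$-invariant, and so $\partial F\neq0$ by Theorem~\ref{thm:key}. By the chromatic Nullstellensatz \cite{BSY}, every nonzero $K(n)$-local $\E_\infty$-ring maps to the Lubin--Tate theory $E'$ of an algebraically closed field. We conclude by Corollary~\ref{cor:torsor}.
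\end{proof}

\subsection{The sphere}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Let $F\colon\Cat\to\Sp$ be a K\"unneth invariant and $B=\partial F$. By Corollary~\ref{cor:torsor} it suffices to construct an $\E_\infty$-map $B\to\bS$.

Fix a prime $p$. We claim that $\F_p\otimes F$ is not $\A^1$-invariant. Otherwise $\bS\to F(W)$ would be an isomorphism on mod $p$ homology. The $p$-complete sphere $\bS_p$ is local for mod $p$ homology, so $\bS\to\bS_p$ would factor through $F(W)$, and hence through the $K(2)$-acyclic spectrum $\K(W)$. This is absurd, since $\bS\to\bS_p$ is nonzero on $K(2)$-homology.

By Theorem~\ref{thm:key} and Proposition~\ref{prop:field} we get $\F_p\otimes B\simeq\F_p^{S^1}$. In particular there is an $\E_\infty$-map $B\to\F_p$. The algebra $\F_p^{S^1}\simeq\colim_j\F_p^{B\Z/p^j}$ has vanishing cotangent complex over $\F_p$, as do the cochains on any $p$-finite space \cite[\S2.4]{DAG13}. So $B$ has no nonzero derivations, in any degree, into $\F_p$ or into a module which is a finite extension of copies of $\F_p$. The map $B\to\F_p$ therefore lifts uniquely through the tower of the $\Z/p^j$, and then through the Postnikov tower of $\bS_p$. We obtain a map $B\to\bS_p$ for every $p$.

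It follows that $\Q\otimes B\neq0$. By Proposition~\ref{prop:field}, $\Q\otimes B\simeq\Q^{S^1}$, which is free on a class of degree $-1$. So $\Map(B,A)\simeq K(A,1)$ is non-empty and connected for every discrete $\Q$-algebra $A$. The arithmetic square presents $\bS$ as the pullback of
\[ \Q\longrightarrow\Q\otimes\prod_p\bS_p\longleftarrow\prod_p\bS_p, \]
whose middle term is the discrete ring of finite ad\`eles. Thus $\Map(B,\bS)$ is a fibre product of non-empty spaces over a connected space, and is non-empty.
\end{proof}

Combining Theorems~\ref{thm:sphere} and~\ref{thm:height} with Lemma~\ref{lmm:base} gives the statements over an arbitrary base.

\begin{cor}\label{cor:relative}
Let $k$ be an $\E_\infty$-ring.
\begin{enumerate}
\item Every K\"unneth invariant $\Cat_k\to\Sp$ is equivalent to $\THH(-)\otimes_{\THH(k)}\bS$ for some $\E_\infty$-map $\THH(k)\to\bS$.
\item If $E$ is as in Theorem~\ref{thm:height} and $k$ is $K(n)$-acyclic, there is no K\"unneth invariant from $\Cat_k$ to $K(n)$-local $E$-modules.
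\end{enumerate}
\end{cor}
\begin{proof}
The first part is immediate. In the second, such an invariant would produce ring maps $k\to\THH(k)\to E'$, although $E'$ is not $K(n)$-acyclic.
\end{proof}

\end{document}
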